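\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\II{\mathcal{I}}
\def\TT{\mathcal{T}}
\def\MM{\mathcal{M}}
\def\Ex{\mathbb{E}}
\def\FF{\mathbb{F}_2}

\begin{document}
\title{Generating sets of edges and unconditional bounds\\
on the number of triangulations of the 3-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Collet, Eckmann and Younan bounded the number of triangulations of the 3-ball with $t$ tetrahedra by $C^t$, under an unproved hypothesis on nuclei. We show, with no hypothesis, that this number is at most $C^t\,t^{\theta t}$, where $\theta=14/141<0.0993$. The best earlier exponent was about $0.31$. Our bound is a special case of one for all closed 3-manifolds, and there it is optimal: up to exponential factors, there are $t^{t/10}$ triangulated 3-manifolds with at most $t$ tetrahedra. Since $\theta<1/10$, the spheres form a superexponentially small fraction of them. Gromov's question, whether one can take $\theta=0$, remains open.
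\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with the number of ways to triangulate the 3-ball, or the 3-sphere, with $t$ tetrahedra. One dimension lower, the formulas of Tutte \cite{Tutte} show that the growth is exponential. An exponential bound in dimension 3 would give a finite entropy to simplicial models of gravity \cite{ADJ}. The question whether it holds was raised by Durhuus and J\'onsson \cite{DJ} and by Gromov \cite{Gromov}.

Work on this question has gone in three directions. The first is to find large classes for which the bound is true. The locally constructible spheres of \cite{DJ} form such a class. Benedetti and Ziegler \cite{BZ} showed that it does not contain all spheres, and Benedetti and Pavelka \cite{BP} extended the bound to a wider class.

The second is to reduce the question to special triangulations. Let $\TT_{t,f,n}$ be the set of rooted triangulations of the 3-ball with $t$ tetrahedra, $f$ external faces and $n$ internal nodes. Collet, Eckmann and Younan \cite{CEY} proved that $|\TT_{t,f,n}|\le C^t$, provided such a bound holds for \emph{nuclei}. These are the balls with no internal node in which no internal face has two or more external edges. Durhuus and Pavelka \cite{DP} recently added one-vertex triangulations and special spines to the list of equivalent problems. The hypothesis has not been verified in any of these forms.

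The third is to prove bounds $C^t\,t^{\alpha t}$ which hold for all triangulations. The argument of Rivasseau \cite{Rivasseau} gives $\alpha=1/3$ for spheres. Danielsson \cite{Danielsson} announced $\alpha<0.31$, and this is the smallest value we know of for simplicial spheres. For \emph{coloured} triangulations, which form a different class, Chapuy and Perarnau \cite{CP} showed that the exact exponent for orientable 3-manifolds is $1/6$. Their bound for 3-spheres is the same as for manifolds, and they left the uncoloured case open. There, lower bounds $t^{\varepsilon t}$ for manifolds go back to \cite{ADJ}.

The present paper follows the third direction. Our main result is Theorem~\ref{t:main}, which says that \emph{without any hypothesis on nuclei,}
\[
 |\TT_{t,f,n}|\le C^t\; t^{\frac{14}{141}\,(t-f/2-3n+1)}~.
\]
We deduce it from Theorem~\ref{t:closed}. \emph{The number of triangulated closed 3-manifolds with at most $t$ tetrahedra, with first mod 2 Betti number $\beta$, and with a given value of $g=\#\text{edges}-4\,\#\text{nodes}+10$, is at most}
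\begin{equation}\label{e:intro}
 C^t\; t^{(14g+\beta)/141}~.
\end{equation}
One always has $10\beta\le g\le t$, so the exponent never exceeds $t/10$. We show that this value is attained: \emph{up to exponential factors, there are exactly $t^{t/10}$ triangulated closed 3-manifolds with at most $t$ tetrahedra} (Theorem~\ref{t:manifolds}). This is the simplicial counterpart of the result of \cite{CP}. It also follows that a typical triangulated 3-manifold has $\beta=t/10-O(t/\log t)$, and that the proportion of spheres is at most $C^t\,t^{-t/1410}$ (Corollary~\ref{c:rare}).

We do not prove the exponential bound, nor even a bound $t^{o(t)}$, and so the hypothesis of \cite{CEY} remains open. What we obtain is the best exponent that can hold regardless of the topology, and a strictly smaller one for balls and spheres.

\subsection{The method}

Once the 2d triangulation around each node is known, it remains to say how these triangulations are joined along the edges. If this is known for two edges of a face, it can be deduced for the third. So it is enough to describe a set of edges which \emph{generates} all others by this rule. The edges of a spanning tree cost an exponential factor in total, and each further edge costs a factor $t$. The problem is thus to bound the number $s$ of further edges. This way of counting is close to the use of collapses and of discrete Morse functions in \cite{BZ,Benedetti}.

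We bound $s$ in two ways. The first is to add the nodes in a random order, which gives
\[
 s\le g/10-\Delta
\]
with an explicit defect $\Delta\ge0$. The averaging over orders underlies the $\mu$-numbers of Bagchi and Datta \cite{BD}. The planar inequality which gives $\Delta\ge0$ is due to Burton, Datta, Singh and Spreer \cite{BDSS}. Murai and Novik \cite{MN} used the $\mu$-numbers in the same way to bound the rank of the fundamental group by $g/10$.

The second bound handles the case where $\Delta$ is small. We prove in Sect.~\ref{s:planar} a quantitative form of the inequality of \cite{BDSS}. It shows that, after some elementary moves, a small defect forces a small set of edges to meet every face. The edges which this set fails to generate then form a cocycle, and this leads to
\[
 s\le\beta+140\,\Delta~.
\]
Eliminating $\Delta$ gives the exponent in \eqref{e:intro}. Both bounds on $s$ are proved in Sect.~\ref{s:part1}, and the counting is done in Sect.~\ref{s:part2}.

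\subsection{Comparison with 2d}

On a closed surface, take a spanning tree and a spanning tree of the dual graph which does not cross it. Exactly $\beta$ edges are left over. Together with the first tree they generate everything, as one sees by removing the leaves of the dual tree one at a time. Thus $s=\beta$ in 2d, and the sphere needs no further edge.

In 3d, $s$ can exceed $\beta$. For a sphere, $s=0$ is a form of the collapsibility criterion of \cite{BZ}, which fails for their knotted examples. All we have in general is $\beta\le s\le g/10$. The exponent in \eqref{e:intro} is a weighted mean of these two extremes.

\section{Definitions and notation}\label{s:notation}

\subsection{Closed triangulations and flowers}

All triangulations are simplicial complexes, and they are counted up to isomorphism. As in \cite{CEY}, the simplices of dimension $0,1,2$ are called nodes, edges and faces. A root of a 3-ball is an external face with labeled nodes. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

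A \emph{closed triangulation} $T$ is a triangulation of a connected 3-manifold without boundary. The \emph{flower} $\II(x)$ of a node $x$ is its link, a triangulation of $S^2$. The \emph{degree} of an edge $(x,y)$ is the number of tetrahedra around it. It equals the degree of $y$ in $\II(x)$, and that of $x$ in $\II(y)$.

Let $T$ have $t$ tetrahedra, $e$ edges and $v$ nodes. The Euler relation reads $e=t+v$. Each node lies in at least 4 tetrahedra, so $5\le v\le t$. We set
\begin{equation}\label{e:g}
 g(T)=e-4v+10=t-3v+10\le t~,\qquad \beta(T)=\dim H^1(T;\FF)~.
\end{equation}
The number $g$ is usually denoted by $g_2$.

A \emph{missing triangle} of a triangulation of $S^2$ is a 3-cycle which does not bound a face. A \emph{missing tetrahedron} of $T$ is a set of 4 nodes which is not a tetrahedron, although its 4 triples are faces. These faces form a two-sided sphere, which may or may not separate $T$. Any 3 nodes of a missing tetrahedron form a missing triangle in the flower of the fourth.

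\subsection{Generating sets}

\begin{definition}
A set of edges of $T$ is \emph{saturated} if no face has exactly 2 of its edges in the set. A set $F$ of edges \emph{generates} the smallest saturated set containing it. If this is the set of all edges, $F$ is a \emph{generating set}. We put
\[
 s(T)=\min\{\,|F|-v+1 : F \text{ is a generating set}\,\}~.
\]
\end{definition}

Adding the third edge of a face does not change the components of a graph. A generating set therefore contains a spanning tree, and $s(T)\ge0$. Moreover, a mod 2 cocycle which vanishes on a generating set $F$ is zero. So the space of cocycles has dimension at most $|F|$. The coboundaries have dimension $v-1$, and we get
\begin{equation}\label{e:betas}
 \beta(T)\le s(T)~.
\end{equation}

\section{Some planar considerations: Random subgraphs of a triangulation}\label{s:planar}

This section deals only with a triangulation $L$ of $S^2$, and it can be read on its own. Color each node black with probability $p$ and white otherwise, independently. Let $\kappa$ be the number of components of the subgraph induced on the black nodes, with $\kappa=0$ if there are none.

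\begin{definition}
If $L$ has $m$ nodes, we set
\[
 \sigma(L)=\int_0^1\Ex_p[\kappa]\,dp~,\qquad
 \delta(L)=\frac m{20}+\frac35-\sigma(L)~.
\]
We call $\delta(L)$ the \emph{defect} of $L$.
\end{definition}

The separation index of \cite{BDSS} is $(m+1)(\sigma-1)$, and their inequality says that $\delta\ge0$. We will recover it on the way to a stronger one. All integrals below are instances of $\int_0^1p^i(1-p)^j\,dp=i!\,j!/(i+j+1)!$.

For the boundary of a tetrahedron, $\sigma=4/5$ and $\delta=0$. In the octahedron, a nonempty black set is connected unless it is a pair of antipodes. Hence $\sigma=6/7+3/105$ and $\delta=1/70$.

\begin{lemma}\label{l:sum}
Cut $L$ along a missing triangle and close each of the two discs with one face. If $L_1$ and $L_2$ are the resulting spheres, then $\delta(L)=\delta(L_1)+\delta(L_2)$.
\end{lemma}

\begin{proof}
The black subgraphs of $L_1$ and $L_2$ meet in a clique. So $\kappa=\kappa_1+\kappa_2-1$ if the triangle has a black node, and $\kappa=\kappa_1+\kappa_2$ otherwise. This gives $\sigma(L)=\sigma(L_1)+\sigma(L_2)-3/4$. Since $m=m_1+m_2-3$ and $3/20+3/5=3/4$, the claim follows.
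\end{proof}

We call $L$ \emph{prime} if it has no missing triangle and is not the boundary of a tetrahedron. In a prime triangulation, the neighbors of each node form a chordless cycle of length at least 4. The ends of an edge have exactly 2 common neighbors, and so contracting the edge gives again a triangulation of $S^2$.

\begin{lemma}\label{l:contract}
Let $L$ be prime, let $(a,b)$ be an edge, and let $y,z$ be the common neighbors of $a$ and $b$. A \emph{detour} is a path from $a$ to $b$, other than the edge $(a,b)$, which avoids $y$ and $z$. Let $q(p)$ be the probability that some detour has all its interior nodes black. If $L'$ is obtained by contracting $(a,b)$, then
\[
 \delta(L)\ge\delta(L')+2\int_0^1p(1-p)^3q(p)\,dp~.
\]
\end{lemma}

\begin{proof}
Fix the colors outside $\{a,b\}$, and let $\kappa_0$ be the number of black components there. Let $A$ and $B$ be the sets of those components which are adjacent to $a$ and to $b$. If neither node, only $a$, only $b$, or both nodes are black, then $\kappa$ equals, respectively,
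\[
 \kappa_0~,\qquad \kappa_0+1-|A|~,\qquad \kappa_0+1-|B|~,\qquad \kappa_0+1-|A\cup B|~.
\]
In $L'$ only the first and the last case occur, with probabilities $1-p$ and $p$. Subtracting the two expectations, we find
\[
 \sigma(L)-\sigma(L')=\int_0^1p(1-p)\,\Ex_p\bigl[1-|A\cap B|\bigr]\,dp~.
\]
If $y$ or $z$ is black, then $|A\cap B|\ge1$. If both are white, this still holds when some detour has a black interior. Finally, suppose that both are black and that some detour has a white interior. This detour and $(a,b)$ form a cycle which separates $y$ from $z$, so $|A\cap B|\ge2$. The events about detours are independent of the colors of $y$ and $z$. Therefore
\[
 \Ex_p\bigl[1-|A\cap B|\bigr]\le(1-p)^2\bigl(1-q(p)\bigr)-p^2q(1-p)~.
\]
Multiply by $p(1-p)$ and integrate, replacing $p$ by $1-p$ in the last term. This gives $\sigma(L)-\sigma(L')\le 1/20-2\int_0^1p(1-p)^3q(p)\,dp$, which is the assertion.
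\end{proof}

An edge of a prime triangulation is \emph{safe} if it lies on no chordless 4-cycle. Contracting a safe edge $(a,b)$ gives a prime triangulation. Indeed, a 3-cycle of $L'$ comes from a 3-cycle of $L$, or from a 4-cycle through $(a,b)$. In the second case there is a chord, so it also comes from a 3-cycle of $L$. It therefore bounds a face. Moreover $L$ has at least 6 nodes, so $L'$ is not the boundary of a tetrahedron.

\begin{lemma}\label{l:safe}
Let $L$ be prime and different from the octahedron. Then $L$ has a safe edge $(a,b)$ for which one of the following holds:
\begin{enumerate}
\item[1)] The node $a$ has degree 4.
\item[2)] All nodes of $L$ have degree at least 5, and a common neighbor $y$ of $a$ and $b$ has degree 5.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that some node $a$ has degree 4, with neighbors $b,y,b',z$ in cyclic order. If $(a,b)$ is not safe, then $b$ and $b'$ have a common neighbor $u$ outside these 5 nodes. If $(a,y)$ is not safe, then $y$ and $z$ have such a neighbor $u'$. By planarity the paths $[b,u,b']$ and $[y,u',z]$ meet, so $u=u'$. We then have the graph of an octahedron. Its 8 triangles are faces, and so $L$ is the octahedron. Hence one of the two edges is safe, and 1) holds.

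Suppose now that all degrees are at least 5. If $L$ has no chordless 4-cycle, take a node $y$ of degree 5 and any edge $(a,b)$ on the cycle of its neighbors. Otherwise, among the discs bounded by a chordless 4-cycle, choose a disc $D$ with the fewest interior nodes. Let $q_1,q_2,q_3,q_4$ be its boundary nodes, in cyclic order.

No interior node $u$ is adjacent to two opposite boundary nodes, say $q_1$ and $q_3$. For otherwise, by minimality, the cycles $q_1q_2q_3u$ and $q_1q_4q_3u$ would have chords. These can only be $(u,q_2)$ and $(u,q_4)$, and then $u$ would have degree 4.

It follows that each $q_i$ has at least 2 neighbors in the interior of $D$, so that its degree in $D$ is at least 4. The Euler relation for $D$ is
\[
 \sum_{u\text{ interior}}(6-\deg u)+\sum_{i=1}^4(4-\deg_Dq_i)=6~.
\]
Hence some interior node $y$ has degree 5. At most 2 of its neighbors are on the boundary. So the cycle of its neighbors has an edge $(a,b)$ with both ends in the interior of $D$.

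Consider a 4-cycle through $(a,b)$. Its nodes lie in $D$, and so do its edges, because the boundary of $D$ has no chord. It thus bounds a disc with fewer interior nodes than $D$, and must have a chord. So $(a,b)$ is safe.
\end{proof}

For prime $L$, let $h(L)$ be the number of nodes of degree at least 5, except that we set $h(L)=4$ for the octahedron.

\begin{proposition}\label{p:defect}
Every triangulation of $S^2$ has $\delta(L)\ge0$. If $L$ is prime, then
\[
 \delta(L)\ge h(L)/280~.
\]
\end{proposition}

\begin{proof}
The first statement follows from the second by Lemma~\ref{l:sum}. We prove the second by induction on the number of nodes. For the octahedron it is an equality. Otherwise, contract the edge $(a,b)$ of Lemma~\ref{l:safe} to obtain a prime $L'$. The degrees of $y$ and $z$ drop by 1, the new node has degree $\deg a+\deg b-4$, and the other degrees do not change.

If $y$ has degree 5, the cycle of its neighbors gives a detour with 3 interior nodes. (This cycle avoids $z$, since the cycle around $a$ is chordless.) The same is true for $z$. If one of the two has degree 5, we therefore have $q(p)\ge p^3$, and Lemma~\ref{l:contract} gives
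\begin{equation}\label{e:gain}
 \delta(L)-\delta(L')\ge2\int_0^1p^4(1-p)^3\,dp=\frac2{280}~.
\end{equation}

In case 1), the new node has the degree of $b$. So $h(L)-h(L')$ is at most the number of nodes of degree 5 among $y$ and $z$. If there is none we use $\delta(L)\ge\delta(L')$, and otherwise we use \eqref{e:gain}.

In case 2), if $\deg z\ge6$ then $h(L)-h(L')\le2$, and \eqref{e:gain} is again enough. If $\deg z=5$, then $h(L)-h(L')\le3$. We now have two detours, $[a,u_1,u_2,u_3,b]$ around $y$ and $[a,w_1,w_2,w_3,b]$ around $z$. We claim that they share at most one interior node.

First, $u_1\ne w_1$, because $\deg a\ge5$. Next, $u_1\ne w_3$, because $a$ and $b$ have no third common neighbor. Finally, $u_1\neq w_2$, since otherwise $a\,u_1w_3\,b$ would be a chordless 4-cycle through the safe edge. The same arguments apply to $u_3$, $w_1$ and $w_3$, so only $u_2=w_2$ is possible. Thus $q(p)\ge2p^3-p^5$, and
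\[
 \delta(L)-\delta(L')\ge2\Bigl(\frac2{280}-\frac1{840}\Bigr)=\frac1{84}>\frac3{280}~.
\]
This completes the induction.
\end{proof}

We need one more fact about prime triangulations.

\begin{lemma}\label{l:three}
If a prime triangulation has a face whose 3 nodes have degree 4, then it is the octahedron.
\end{lemma}

\begin{proof}
Consider the tips of the 3 faces adjacent to the given one. The degree condition makes them distinct and pairwise adjacent. They therefore bound a face, and this face closes up an octahedron.
\end{proof}

\section{Part I: Finding a small generating set}\label{s:part1}

For a closed triangulation $T$, we define the \emph{total defect}
\[
 \Delta(T)=\sum_x\delta\bigl(\II(x)\bigr)\ge0~,
\]
where the sum is over all nodes of $T$.

\subsection{Adding the nodes in random order}

\begin{proposition}\label{p:random}
Every closed triangulation satisfies $s(T)\le g(T)/10-\Delta(T)$.
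\end{proposition}

\begin{proof}
Give the nodes independent heights, uniform in $[0,1]$. For each node $x$, consider the subgraph of $\II(x)$ induced on the nodes lower than $x$. For each of its components, choose one edge from $x$ to that component. Let $F$ be the set of all chosen edges.

We claim that $F$ is generating. Assume that all edges between nodes lower than $x$ have been generated. Let $y,z$ be lower than $x$ and adjacent in $\II(x)$. Then $(x,y,z)$ is a face, so $(x,z)$ is generated as soon as $(x,y)$ is. Hence each chosen edge yields all edges from $x$ to its component, and the claim follows by induction on the height.

Given that $x$ has height $p$, the nodes of $\II(x)$ are lower than $x$ independently with probability $p$. The flowers have $2e$ nodes in total, and so
\[
 \Ex\,|F|-v+1=\sum_x\sigma\bigl(\II(x)\bigr)-v+1
 =\frac{2e}{20}+\frac{3v}5-\Delta-v+1=\frac g{10}-\Delta~.
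\]
Some choice of heights does at least as well as the average.
\end{proof}

With \eqref{e:betas}, this recovers the known inequality \cite{NS}
\begin{equation}\label{e:ns}
 0\le10\,\beta(T)\le g(T)~.
\end{equation}

\subsection{The two elementary moves}

Proposition~\ref{p:defect} gives a gain only for prime flowers, so we have to deal with missing triangles. We use two moves which are familiar from the study of triangulations with small $g$, see \cite{Walkup,BS}.

\subsubsection{Split-a-node}

Let $(a,b,c)$ be a missing triangle of $\II(x)$ which is not a face of $T$. It divides $\II(x)$ into two discs $D_1$ and $D_2$. Replace $x$ by two new nodes $x_1$ and $x_2$. Join $x_i$ to all faces of $D_i$, and add the tetrahedra $(x_1,a,b,c)$ and $(x_2,a,b,c)$.

The result is simplicial because the face $(a,b,c)$ is new. We have replaced a ball by a ball with the same boundary, so the manifold does not change. There are 2 more tetrahedra and 1 more node. Thus $(t,g,\beta)$ changes by $(+2,-1,0)$.

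\subsubsection{Cut-a-handle}

Take a missing tetrahedron which does not separate $T$. Cut $T$ open along its 4 faces, and close each of the two boundary spheres with one tetrahedron.

The result is a closed triangulation, and the old manifold is its connected sum with a sphere bundle over the circle. There are 2 more tetrahedra and 4 more nodes. Thus $(t,g,\beta)$ changes by $(+2,-10,-1)$.

\subsection{Reduced triangulations}

\begin{definition}
A closed triangulation is \emph{reduced} if neither move applies. That is, every missing triangle of a flower is a face of $T$, and every missing tetrahedron separates $T$.
\end{definition}

Each move lowers $g$, and $g\ge0$ by \eqref{e:ns}. So any closed triangulation becomes reduced after at most $g(T)$ moves.

\begin{proposition}\label{p:reduced}
Every reduced triangulation satisfies $s(T)\le\beta(T)+140\,\Delta(T)$.
\end{proposition}

\begin{proof}
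We show the following by induction on the number of tetrahedra.

\emph{For each tetrahedron $\tau$ of $T$, there is a set $F$ of at most $v-4+\beta+140\Delta$ edges which, together with the edges of $\tau$, is generating.}

The proposition follows, since 3 edges of $\tau$ generate the other 3.

\medskip\noindent\emph{Case 1: Some flower has a missing triangle.}
Then $T$ has a separating missing tetrahedron $\rho$. Let $B_1$ and $B_2$ be its two sides, with $\tau$ in $B_1$. Let $T_i$ be $B_i$ with $\rho$ filled in as a tetrahedron. Each $B_i$ has at least 2 tetrahedra, so $T_1$ and $T_2$ are closed triangulations smaller than $T$.

They are also reduced. To see this, note that a face or tetrahedron of $T$ with all its nodes in $B_1$ lies in $B_1$, because $B_1$ and $B_2$ share only the nodes of $\rho$. A missing triangle in a flower of $T_1$ is missing in the corresponding flower of $T$. It is therefore a face of $T$, and hence of $T_1$. A missing tetrahedron of $T_1$ is missing in $T$, so it separates $T$. The interior of $B_2$ is connected and lies on one side of it, so it separates $T_1$ as well. The same holds for $T_2$.

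The quantities $v-4$ and $\beta$ are additive in this decomposition, and so is $\Delta$ by Lemma~\ref{l:sum}. Apply the induction hypothesis to $(T_1,\tau)$ and to $(T_2,\rho)$, and let $F$ be the union of the two sets. All faces of $T_1$ and $T_2$ are faces of $T$. So we first generate the edges of $T_1$, which include those of $\rho$, and then the edges of $T_2$.

\medskip\noindent\emph{Case 2: No flower has a missing triangle, and some $\II(x)$ is the boundary of a tetrahedron.}
The edges at $x$ have degree 3. The flowers of the neighbors of $x$ then have a node of degree 3, so they too are boundaries of tetrahedra. Thus $T$ is the boundary of the 4-simplex. For $F$ we take one edge from $\tau$ to the fifth node.

\medskip\noindent\emph{Case 3: All flowers are prime.}
Let $F_0$ consist of
\begin{itemize}
\item $v-4$ edges which, with the edges of $\tau$, connect all nodes;
\item all edges of degree at least 5;
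\item for each node $x$ whose flower is an octahedron, the 2 edges from $x$ to one pair of antipodes in $\II(x)$.
\end{itemize}
An edge of degree at least 5 is counted by $h$ at both of its ends, and an octahedron has $h=4$. By Proposition~\ref{p:defect},
\[
 |F_0|\le v-4+\frac12\sum_xh\bigl(\II(x)\bigr)\le v-4+140\Delta~.
\]

Let $W$ be the space of mod 2 cocycles which vanish on $F_0$ and on the edges of $\tau$. These edges connect all nodes, so $W$ contains no nonzero coboundary, and $\dim W\le\beta$. We can therefore add at most $\beta$ edges to $F_0$ and get a set $F$ on which no nonzero element of $W$ vanishes identically. Let $Y$ be the set generated by $F$ and the edges of $\tau$.

Every face of a flower $\II(x)$ has a node $w$ with $(x,w)\in F_0$. For an octahedron this holds because each face contains one of the two chosen antipodes. For the other flowers it follows from Lemma~\ref{l:three}.

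We deduce that every face $(x,y,z)$ of $T$ has an edge in $Y$. Suppose it has none, and let $(x,y,z,w)$ be a tetrahedron. The face $(y,z,w)$ of $\II(x)$ forces $(x,w)\in Y$. In the same way $(y,w)\in Y$. Since $Y$ is saturated we get $(x,y)\in Y$, a contradiction.

So each face has either 0 or 2 edges outside $Y$. In other words, the indicator function of the complement of $Y$ is a cocycle. It belongs to $W$ and vanishes on $F$, so it is zero. Hence $Y$ contains all edges.
\end{proof}

Adding Proposition~\ref{p:reduced} to 140 times Proposition~\ref{p:random}, we obtain the result of this part.

\begin{corollary}\label{c:s}
Every reduced triangulation satisfies
\[
 s(T)\le\frac{14\,g(T)+\beta(T)}{141}~.
\]
\end{corollary}

\section{Part II: Counting the triangulations}\label{s:part2}

We first count the triangulations with a given bound on $s$, and then the ways to undo the moves. After that we construct many triangulated manifolds, to show that the exponent $1/10$ is attained.

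\subsection{Triangulations with a small generating set}

We use the following consequence of \cite{Tutte}: there are at most $C^m$ triangulations of $S^2$ with $m$ nodes. We fix once and for all a numbering of the nodes of each of them.

\begin{proposition}\label{p:count}
For any real $s\ge0$, there are at most $C^t\,t^s$ closed triangulations $T$ with at most $t$ tetrahedra and $s(T)\le s$.
\end{proposition}

\begin{proof}
Identify each flower of $T$ with one of the numbered triangulations. We call the nodes of $\II(x)$ the \emph{half-edges} at $x$. There are $2e\le4t$ half-edges in all.

An edge $(x,y)$ pairs a half-edge at $x$ with a half-edge at $y$. The cycles around these two half-edges, in $\II(x)$ and in $\II(y)$, are both copies of the link of $(x,y)$. The \emph{gluing} of $(x,y)$ is the pair of half-edges together with this isomorphism of cycles.

Choose a generating set $F$ which consists of a spanning tree and $s(T)$ further edges. Order the nodes by a breadth-first search of the tree, taking the children of each node in the order of its half-edges. We record the following data.
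\begin{enumerate}
\item The list of flowers, in this order. There are at most $2^{4t}$ choices for their sizes, and hence at most $C^t$ lists.
\item For each half-edge, whether it leads to the parent, leads to a child, belongs to a further edge of $F$, or is not in $F$. This gives at most $4^{4t}$ choices. It determines the pairs in the tree: the $j$th half-edge leading to a child is paired with the parent half-edge of flower number $j+1$.
\item The pairing of the other $2s(T)$ half-edges of $F$. Since $s(T)\le2t$, there are at most $(4t)^{s(T)}\le16^t\,t^s$ choices.
\item The isomorphism of cycles for each edge of $F$. An edge of degree $d$ allows $2d\le2^d$ of them, and the degrees add up to at most $6t$. This gives at most $2^{6t}$ choices.
\end{enumerate}
There are thus at most $C^t\,t^s$ records, and each gives the gluings of all edges of $F$.

Suppose we know the gluings of $(x,y)$ and $(x,z)$, and that their half-edges at $x$ are adjacent in $\II(x)$. This is exactly the situation where $(x,y,z)$ is a face. Choose a face $(y,z,w)$ of $\II(x)$. The gluing of $(x,y)$ locates $x$, $z$ and $w$ in $\II(y)$. The gluing of $(x,z)$ locates $x$, $y$ and $w$ in $\II(z)$. We have therefore found the two half-edges of $(y,z)$. We also know the isomorphism of their cycles on the two adjacent nodes $x$ and $w$, and this determines it.

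Since $F$ is generating, repeating this step gives all gluings. We then know which node of $T$ each half-edge leads to. The faces of the flowers now give the list of tetrahedra of $T$.
\end{proof}

\subsection{Undoing the moves}

We cannot afford a factor $t$ for the position of each split. The next lemma avoids it by marking the final triangulation, in the spirit of \cite{STT}.

\begin{lemma}\label{l:undo}
Let $T'$ be a closed triangulation with at most $3t$ tetrahedra. There are at most $6^{3t}(48k)^k$ triangulations which lead to $T'$ by some number of splits and exactly $k$ cuts, in any order. (Here $0^0=1$.)
\end{lemma}

\begin{proof}
We view a triangulation as a set of tetrahedra whose faces are attached in pairs. Each move keeps the old tetrahedra and adds 2 new ones, which we call \emph{twins}. Their corners correspond to each other in a natural way. In a split, the twins are attached to each other along $(a,b,c)$, and we call this face \emph{special} in both of them. All other faces of twins are \emph{ordinary}.

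A move either keeps an old attachment or opens it. If it opens it, the two sides get attached to corresponding ordinary faces of the twins. The old attachments can thus be read from the new ones by the following rule: on entering one of the twins, jump to the other and leave through the corresponding face. By induction on the number of moves we get:
\begin{itemize}
\item[$(*)$] The attachments at any stage are obtained from those of $T'$ by jumping over all twins created later. Along the way, these later twins are entered only through ordinary faces.
\end{itemize}

For each tetrahedron of $T'$, record whether it is original, comes from a cut, or comes from a split. In the last case, record also its special face. This gives 6 choices per tetrahedron. Record in addition how the $2k$ tetrahedra coming from cuts are paired, and how their corners correspond. This gives at most $(2k)^k\,24^k$ choices.

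We claim that these data determine the twins of the splits as well. Let $\tau$ be a tetrahedron from a split whose twin is not yet known. Leave $\tau$ through its special face, and jump over the known twins until we enter a tetrahedron whose twin is not known. Apply $(*)$ to the stage just after $\tau$ was created. It shows that we stop either at a later tetrahedron, entered through an ordinary face, or at the twin of $\tau$, entered through its special face.

The record tells us which of the two has happened. In the second case we have found the twin of $\tau$, and the route gives the correspondence of corners. This case does occur when $\tau$ belongs to the most recent pair which is still unknown. So all pairs are found one after the other, and then $(*)$ gives the original triangulation.
\end{proof}

\subsection{Many triangulated manifolds}

Let $M_t$ be the number of closed triangulations with at most $t$ tetrahedra. We use the \emph{handle addition} of Walkup \cite{Walkup}. Take two tetrahedra of a closed triangulation such that each node of one is at distance at least 3 from each node of the other. Remove them and identify their boundaries by a bijection of their nodes. The result is again a closed triangulation, with 2 tetrahedra fewer.

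\begin{proposition}\label{p:lower}
For $t\ge5$, one has $M_t\ge c^t\,t^{t/10}$.
\end{proposition}

\begin{proof}
We may assume that $t$ is large. Put $b=\lfloor t/10-t/\log t\rfloor$ and $m=4b+2$. Let $S$ be the boundary of the 4-ball formed by the simplices $\{i,\dots,i+4\}$, for $0\le i\le m-5$. It is a 3-sphere with $m$ nodes, each of which has at most 8 neighbors. Its $12b-4$ tetrahedra are $\{0,1,2,3\}$, $\{m-4,\dots,m-1\}$, and
\[
 \tau_{i,j}=\{i,\dots,i+4\}\setminus\{i+j\}~,\qquad 0\le i\le m-5~,\quad j=1,2,3~.
\]
We \emph{mark} the $2b$ tetrahedra
\[
 \tau_{4k,1}=\{4k,4k+2,4k+3,4k+4\}~,\qquad
 \tau_{4k+1,3}=\{4k+1,4k+2,4k+3,4k+5\}~,
\]
where $0\le k<b$. Each node lies in at most 2 marked tetrahedra, and no two marked tetrahedra share a face.

The unmarked tetrahedra are connected through faces. Indeed, for fixed $i$ the $\tau_{i,j}$ are pairwise adjacent. Next, $\tau_{i,2}$ is adjacent to $\tau_{i+1,1}$, and $\tau_{i,3}$ is adjacent to $\tau_{i+1,2}$. At most one of these two pairs contains a marked tetrahedron. Finally, the two end tetrahedra are adjacent to $\tau_{0,2}$ and $\tau_{m-5,2}$.

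We now add handles between marked tetrahedra until only $2r_0$ of them remain, where $r_0=\lceil b/\log b\rceil$. The \emph{weight} of a node is the number of nodes of $S$ which have been merged into it. A node of weight $w$ has at most $8w$ neighbors. A handle uses up one marked tetrahedron at each of two nodes that it merges. So each node continues to lie in at most 2 of the remaining marked tetrahedra.

Suppose that $2r$ marked tetrahedra remain, with $r>r_0$. The weights of their nodes, counted once for each tetrahedron, add up to at most $2m$. Hence at least $r$ of them have total weight at most $2m/r\le12\log b$. We only ever choose among these. As a result, all weights stay below $24\log b$, and all nodes have $O(\log b)$ neighbors.

For a given tetrahedron, only $O(\log^2b)\le r/2$ of the marked ones have a node within distance 2 of it. So there are at least $r^2/4$ unordered pairs available for the next handle. A set of pairs can be obtained in at most $b!$ orders. The number of different sets of pairs is therefore at least
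\[
 \frac1{b!}\prod_{r=r_0+1}^b\frac{r^2}4\ \ge\ \frac{b!}{4^b\,(r_0!)^2}\ \ge\ c^b\,b^b\ \ge\ c^t\,t^{t/10}~.
\]
Here we used $r_0!\le b^{r_0}\le b\exp(b)$. Each resulting triangulation has $10b+2r_0-4\le t$ tetrahedra.

It remains to see that a given triangulation $T$ arises from at most $24t$ sets of pairs. The construction maps the unmarked tetrahedra of $S$ into $T$, and it preserves their adjacencies. Since they are connected through faces, this map is determined by the image of one tetrahedron with ordered corners. There are at most $24t$ such images. The map in turn determines the pairs: two marked tetrahedra are paired exactly when a face of one has the same image as a face of the other.
\end{proof}

\subsection{Combining the bounds}

Let $\MM_{t,g,\beta}$ be the set of closed triangulations $T$ with at most $t$ tetrahedra, $g(T)=g$ and $\beta(T)=\beta$.

\begin{theorem}\label{t:closed}
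There is a constant $C$ such that, for all $t$, $g$ and $\beta$,
\[
 |\MM_{t,g,\beta}|\le C^t\;t^{(14g+\beta)/141}~.
\]
\end{theorem}

\begin{proof}
By \eqref{e:g} and \eqref{e:ns}, we may assume that $0\le10\beta\le g\le t$. Put $\lambda=(14g+\beta)/141$, so that $\lambda\le t/10$.

Apply moves to $T\in\MM_{t,g,\beta}$ until a reduced triangulation $T'$ is reached. Let $k$ be the number of cuts. There are at most $g$ moves, so $T'$ has at most $3t$ tetrahedra. Also $g(T')\le g-10k$ and $\beta(T')=\beta-k$. Corollary~\ref{c:s} gives
\[
 0\le s(T')\le\frac{14(g-10k)+\beta-k}{141}=\lambda-k~.
\]
By Proposition~\ref{p:count} and Lemma~\ref{l:undo}, and since $48k\le5t$,
\[
 |\MM_{t,g,\beta}|\le\sum_{0\le k\le\lambda}C^{3t}\,(3t)^{\lambda-k}\,6^{3t}\,(5t)^k~.
\]
After enlarging $C$, this is at most $C^t\,t^\lambda$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{t:main}
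There is a constant $C$ such that the number of rooted triangulations of the 3-ball with $t$ tetrahedra, $f$ external faces and $n$ internal nodes satisfies
\[
 |\TT_{t,f,n}|\le C^t\;t^{\frac{14}{141}\,(t-f/2-3n+1)}~.
\]
The number of triangulations of the 3-ball, and that of the 3-sphere, with at most $t$ tetrahedra is at most $C^t\,t^{14t/141}$.
\end{theorem}

\begin{proof}
Close the ball by a cone over its boundary, which has $f/2+2$ nodes. We get a 3-sphere with $t+f\le5t$ tetrahedra and $n+f/2+3$ nodes. It has $\beta=0$, and by \eqref{e:g},
\[
 g=t-f/2-3n+1\le t~.
\]
The rooted ball is recovered from the sphere by choosing the apex of the cone and the root. This can be done in at most $5t\cdot24t$ ways. Hence
\[
 |\TT_{t,f,n}|\le120\,t^2\,|\MM_{5t,g,0}|~,
\]
and Theorem~\ref{t:closed} gives the first bound. Summing it over the polynomially many possible f-vectors gives the statement for balls. For spheres, sum Theorem~\ref{t:closed} over $g\le t$ with $\beta=0$.
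\end{proof}

Without a condition on the topology, the bound of Theorem~\ref{t:closed} cannot be improved beyond exponential factors.

\begin{theorem}\label{t:manifolds}
For $t\ge5$, the number of triangulated closed 3-manifolds with at most $t$ tetrahedra satisfies
\[
 c^t\,t^{t/10}\le M_t\le C^t\,t^{t/10}~.
\]
\end{theorem}

\begin{proof}
The lower bound is Proposition~\ref{p:lower}. For the upper bound, sum Theorem~\ref{t:closed} over $0\le10\beta\le g\le t$.
\end{proof}

\begin{corollary}\label{c:rare}
Choose $T$ uniformly among the closed triangulations with at most $t$ tetrahedra. The probability that $T$ is a sphere, or even that $\beta(T)=0$, is at most $C^t\,t^{-t/1410}$. Moreover, there is a constant $A$ such that, with probability at least $1-2^{-t}$,
\[
 \frac t{10}-\frac{At}{\log t}\le\beta(T)\le\frac t{10}~.
\]
\end{corollary}

\begin{proof}
Write $\beta=t/10-u$, where $u\ge0$ by \eqref{e:ns}. Since $g\le t$, we have $(14g+\beta)/141\le t/10-u/141$. By Theorem~\ref{t:closed} and Proposition~\ref{p:lower}, the probability that $\beta(T)\le t/10-u$ is therefore at most $C^t\,t^{-u/141}$. For the first statement take $u=t/10$. For the second take $u=At/\log t$, with $A$ large.
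\end{proof}

\end{document}
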